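\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assum}{Assumption}
\newcommand\R{\mathbf{R}}
\newcommand\U{\mathbf{U}}
\newcommand\so{\mathfrak{so}}
\newcommand\dd{\,{\rm d}}
\newcommand\e{\varepsilon}
\newcommand\sw{\varsigma_{\rm wave}}
\newcommand\sm{\varsigma_{\rm mult}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textrm{(\theenumi)}}
\numberwithin{equation}{section}

\begin{document}

\title[Wave equation and multipliers on generic groups]
{Wave equation and spectral multipliers on generic groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a stratified group of step two whose layers have dimensions $d_1$ and $d_2$. We prove that on a generic group the Miyachi--Peral estimates for the wave equation hold in the Euclidean range, endpoints apart, if and only if $d_2<d_1$. The Mihlin--H\"ormander theorem holds with half the topological dimension if and only if $d_2\le 2\lceil d_1/2\rceil$. We also compute both critical exponents as explicit functions of $d_1$ and $d_2$, for all but the largest $\lfloor d_1/2\rfloor-1$ values of $d_2$. For $d_1\ll d_2\ll d_1^2$ they are asymptotic to half the homogeneous dimension.

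The upper bounds follow from two estimates valid on every group of step two. Their proofs use a refinement of the finite speed propagation property and require no parametrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be the nonnegative Laplacian on $\R^d$ and let $0\ne\chi\in C_c^\infty(0,\infty)$. The norm of $\chi(\Delta)e^{it\sqrt\Delta}$ on $L^1$ grows like $|t|^{(d-1)/2}$. If $F$ is supported in $[1/2,2]$ and has more than $d/2$ derivatives in $L^2$, then $F(\Delta)$ is bounded on $L^1$. These two facts underlie the estimates of Miyachi and Peral \cite{Mi,Pe} and the Mihlin--H\"ormander multiplier theorem. For a general operator $L$ we write $\sw$ and $\sm$ for the exponents which replace $(d-1)/2$ and $d/2$.

In \cite{Si} Sikora showed that on a doubling space finite speed propagation and an on-diagonal bound imply both sharp Gaussian bounds and the weak type $(1,1)$ of Riesz transforms. His method is to locate a kernel by means of the wave equation and then to pass from $L^2$ to $L^1$ by the Cauchy--Schwarz inequality on a ball. For Riesz transforms the doubling dimension plays no role, and for the Laplace--Beltrami and magnetic Schr\"odinger operators the doubling condition has now been removed \cite{CJLL,Ou}. For oscillating functions of $L$ the same method gives exponents equal to half the doubling dimension (see \cite{CS,SW}), and the main question is how far these are from the truth.

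The model case for this question is a sub-Laplacian on a stratified group of topological dimension $d$ and homogeneous dimension $Q$. Christ \cite{Ch} and Mauceri and Meda \cite{MaMe} proved that $\sm\le Q/2$. Hebisch \cite{He} and M\"uller and Stein \cite{MS1} discovered that on Heisenberg groups $Q$ can be replaced by $d$. One always has
\begin{equation}\label{known}
\sm\ge d/2,\qquad \sw\ge (d-1)/2
\end{equation}
(see \cite{MM3,MMN}). In step two the equality $\sm=d/2$ has been proved for M\'etivier groups, for the free group $N_{3,2}$, for Heisenberg--Reiter and related groups, and when $d\le7$ or the second layer has dimension at most two \cite{He,MM1,Ma2,MM2}. The general problem is listed as open, already in step two, in the recent work \cite{HY} on the Engel group.

Less is known about the wave equation. The equality $\sw=(d-1)/2$ is due to M\"uller and Stein \cite{MS2} for Heisenberg groups, to M\"uller and Seeger \cite{MSe} for groups of Heisenberg type, and to Martini and M\"uller \cite{MM4} for M\'etivier groups. In \cite{MM4} the authors ask about wider classes of groups and suggest that the equality might hold whenever $\sm=d/2$. M\'etivier groups are scarce: the dimensions $d_1,d_2$ of their layers satisfy $d_2=O(\log d_1)$.

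The aim of this paper is to answer both questions for generic groups of step two. We show that generically
$$
\sw=\frac{d-1}2\iff d_2<d_1,\qquad\quad
\sm=\frac d2\iff d_2\le 2\Big\lceil \frac{d_1}2\Big\rceil ,
$$
and we give a formula for the two exponents beyond these ranges (Theorem~\ref{main}). The suggestion of \cite{MM4} turns out to be false on $N_{3,2}$. Moreover, for $d_1\ll d_2\ll d_1^2$ the exponent $Q/2$ given by the abstract method is asymptotically correct.

For the upper bounds we keep the scheme of \cite{Si} but replace balls by much smaller sets. A wave with a given central frequency is confined to a slab in the first layer. Confinement of this kind is behind the weighted estimates in \cite{He,MM2,Ni}. We add the observation that inside the slab the speed of propagation in the central directions is reduced. To gain a further half of a derivative for the wave propagator we subordinate it to the Schr\"odinger group, as in \cite{MSe}, and show that each piece of the kernel lives on a thin shell. This step avoids any study of caustics. It uses o-minimality in a way suggested by the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. The lower bounds build on the stationary phase argument of \cite{MM3}, which we carry out near a degenerate nonzero central frequency instead of the origin.

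\section{Assumptions and notation}

Put $n=d_1$. We equip the space $\so(n)$ of real skew-symmetric matrices with the scalar product $\mu\cdot\nu=\frac12\tr\mu^\top\nu$ and its norm $|\cdot|$. The operator norm is denoted by $\|\cdot\|$. Let $W\subseteq\so(n)$ be a subspace of dimension $d_2\ge1$. For $x,x'\in\R^n$ define $[x,x']\in W$ by $\mu\cdot[x,x']=\langle\mu x,x'\rangle$, $\mu\in W$. Let $G=\R^n\times W$ with the product
$$
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']).
$$
The vector fields $X_j=\partial_{x_j}+\frac12[x,e_j]\cdot\nabla_u$ are left-invariant and $\widetilde X_j=\partial_{x_j}-\frac12[x,e_j]\cdot\nabla_u$ are right-invariant. We put $\nabla=(X_1,\dots,X_n)$ and $L=-\sum X_j^2$. Every homogeneous sub-Laplacian on a stratified group of step two is of this form. We say that a statement holds for \emph{generic} $W$ if it holds outside a proper algebraic subset of the Grassmannian of $d_2$-dimensional subspaces of $\so(n)$.

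We write $d=n+d_2$, $Q=n+2d_2$ and $\delta_r(x,u)=(rx,r^2u)$. The control distance from $g\in G$ to the identity is $|g|$, and $|E|$ is the Lebesgue measure of a set $E$. The norm $\|F(L)\|_{1\to1}$ on $L^1(G)$ equals the $L^1$ norm of the convolution kernel of $F(L)$, and it does not change when $F$ is dilated. Let $\sm$ be the infimum of all $s\ge0$ such that
$$
\|F(L)\|_{1\to1}\le C\|F\|_{H^s(\R)}\quad\text{for all $F$ supported in }[1/2,2].
$$
Let $\sw$ be the infimum of all $s\ge 0$ such that
$$
\|\chi(L)e^{it\sqrt L}\|_{1\to1}\le C_\chi(1+|t|)^s\quad\text{for all }\chi\in C_c^\infty(0,\infty),\ t\in\R .
$$
Clearly $\sw\le\sm$.

We use three standard facts. First, if $F$ is a Schwartz function on $[0,\infty)$, then the kernel of $F(L)$ is a Schwartz function which depends continuously on $F$ \cite{Hu}. Second, the Riesz transforms of all orders are bounded on $L^2$ \cite{Fo}: if $X^I$ is a product of $|I|$ of the fields $X_j$, then
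\begin{equation}\label{riesz}
\|X^If\|_2\le C_I\|L^{|I|/2}f\|_2 .
\end{equation}
Third, let $p_z$ be the kernel of $e^{-zL}$, ${\rm Re}\,z>0$, and put $f^\mu(x)=\int_W f(x,u)e^{-i\mu\cdot u}\dd u$. Mehler's formula (see \cite[Proposition~4]{MM3}) states that
\begin{equation}\label{mehler}
p_z^\mu(x)=(4\pi z)^{-n/2}\prod_j\frac{zb_j}{\sinh zb_j}\,
\exp\big(-\tfrac14\langle B_\mu\coth(zB_\mu)x,x\rangle\big).
\end{equation}
Here $B_\mu=(\mu^\top\mu)^{1/2}$, and $\pm ib_j$, $b_j>0$, are the nonzero eigenvalues of $\mu$. Let $\U=-i\nabla_u$, so that $(m(\U)f)^\mu=m(\mu)f^\mu$. Since $\|p_z^\mu\|_2^2=p^\mu_{2{\rm Re}\,z}(0)$, we have
\begin{equation}\label{pl}
\|m(\U)p_z\|_2\le C({\rm Re}\,z)^{-n/4}\|m\|_{L^2(W)} .
\end{equation}

For $\nu\in W$ put $\Lambda_\nu=(I+\nu^\top\nu)^{1/2}$ and define symmetric convex bodies
\begin{align*}
A_\nu&=\{N\in W:\ \|N\Lambda_\nu^{-1}\|\le1\},\\
\Omega_\nu&=\{N\in W:\ N=M\Lambda_\nu-\Lambda_\nu M^\top\text{ for a real matrix }M,\ \|M\|\le1\},\\
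P_\nu&=\{(x,u)\in G:\ |\Lambda_\nu x|\le1,\ |N\cdot u|\le1\text{ for all }N\in\Omega_\nu\}.
\end{align*}
The set $P_\nu$ will replace the unit ball for waves with central frequency $\nu$. If $C\ge1$ and $|\Lambda_{\nu'}x|\le C|\Lambda_\nu x|$ for all $x$, then $\|\Lambda_{\nu'}\Lambda_\nu^{-1}\|\le C$, and so
\begin{equation}\label{slow}
A_{\nu'}\subseteq CA_\nu,\qquad \Omega_{\nu'}\subseteq C\Omega_\nu,\qquad P_\nu\subseteq\delta_CP_{\nu'} .
\end{equation}
Note that $|\Lambda_\nu x|^2=|x|^2+|\nu x|^2$. Hence the norms $|\Lambda_\nu x|$ and $|\Lambda_{\nu'}x|$ are comparable when $|\nu-\nu'|$ is bounded, and also when $\nu'\in\nu+\frac12A_\nu$.

The \emph{corank} of $\mu$ is $\dim\ker\mu$. For $\mu\neq0$ it belongs to
$$
\mathcal K=\{k:\ 0\le k\le n-2,\ k\equiv n \bmod 2\}.
$$
The \emph{compression} of $N$ to a subspace $V\subseteq\R^n$ is $\Pi_VN|_V\in\so(V)$, where $\Pi_V$ is the orthogonal projection. Some of our results require the following condition.

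\begin{assum}\label{tr}
For every nonzero $\mu\in W$ the compression maps $W$ onto $\so(\ker\mu)$.
\end{assum}

This condition depends only on the group and not on the choice of the sub-Laplacian. It holds trivially for M\'etivier groups, that is, when all nonzero elements of $W$ are invertible. The matrices of corank $k$ form a manifold $Z_k\subseteq\so(n)$ whose tangent space at $\mu$ is the kernel of the compression to $\ker\mu$. So Assumption~\ref{tr} says that $W$ is transversal to $Z_k$ for all $k\in\mathcal K$. By the parametric transversality theorem it fails only for a null set of $W$. This set is semialgebraic, so \emph{Assumption~\ref{tr} holds for generic $W$}.

Let $\mu_0\in W$ have corank $k\in\mathcal K$. For $\mu\in W$ close to $\mu_0$ let $V(\mu)$ be the spectral subspace of $B_\mu$ which corresponds to its $k$ smallest eigenvalues. Project a fixed orthonormal basis of $\ker\mu_0$ on $V(\mu)$ and apply the Gram--Schmidt process. This gives an $n\times k$ matrix $O'(\mu)$ which is smooth in $\mu$ and depends only on $V(\mu)$. Put
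\begin{equation}\label{block}
m(\mu)=O'(\mu)^\top\mu\,O'(\mu)\in\so(k).
\end{equation}
If $m(\mu)=0$, then ${\rm d}m_\mu(N)=O'(\mu)^\top NO'(\mu)$. Thus under Assumption~\ref{tr} the map $m$ is a submersion near $\mu_0$. In particular, if the corank $k$ occurs in $W$, then so do all smaller elements of $\mathcal K$.

Throughout, $R$ is a large parameter. A quantity is \emph{negligible} if it is $O(R^{-j})$ for every $j$.

\section{Main results}

For $k\in\mathcal K$ put
\begin{equation}\label{D}
\rho_k=\min\Big\{k(n-k),\ d_2-1-\binom k2\Big\},\qquad D_k=d_2+k+\rho_k ,
\end{equation}
and let $D=\max_{k\in\mathcal K}D_k$. This number depends only on $d_1$ and $d_2$. Let $\ell=\binom n2-d_2$ be the codimension of $W$.

\begin{theorem}\label{main}
For every pair $(d_1,d_2)$ and generic $W$ the following statements hold.
\begin{enumerate}
\item $\sw=(d-1)/2$ if and only if $d_2<d_1$.
\item $\sm=d/2$ if and only if $d_2\le2\lceil d_1/2\rceil$.
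\item If $\ell\ge\lfloor d_1/2\rfloor-1$, then
$$
\sw=\tfrac12\max\{d-1,D\},\qquad \sm=\tfrac12\max\{d,D\}.
$$
Otherwise $D+\ell+1-\lfloor d_1/2\rfloor\le2\sw\le2\sm\le D$.
\end{enumerate}
\end{theorem}

For the upper bounds the genericity condition is explicit.

\begin{theorem}\label{upper}
If Assumption~\ref{tr} holds, then $\sw\le\frac12\max\{d-1,D\}$ and $\sm\le\frac12\max\{d,D\}$. In particular $\sw=(d-1)/2$ if $d_2<d_1$, and $\sm=d/2$ if $d_2\le2\lceil d_1/2\rceil$.
\end{theorem}

We deduce Theorem~\ref{upper} from a result which needs no assumption on $W$.

\begin{theorem}\label{all}
Let $W$ be arbitrary and let $\beta\ge0$.
\begin{enumerate}
\item If $\int_{|\nu|\le R}|P_\nu|^{1/2}\dd\nu=O(R^\beta)$, then $\sw\le(d-1)/2+\beta$.
\item If $\int_{|\nu|\le R}|P_\nu|^{1/2}|A_\nu|^{-1/2}\dd\nu=O(R^\beta)$, then $\sm\le d/2+\beta$.
\end{enumerate}
\end{theorem}

{\em Remarks.} 1. We have $D_k\le 2d_2-1+k-\binom k2$, which is at most $2d_2$, and at most $2d_2-1$ if $k\ge3$. Moreover, whenever these indices belong to $\mathcal K$,
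\begin{gather*}
D_1=d_2+\min\{n,d_2\},\qquad D_2=d_2+\min\{2n-2,d_2\},\\
D_3=d_2+\min\{3n-6,d_2-1\}.
\end{gather*}
Since $d_2\le\binom n2$, it follows that
\begin{equation}\label{arith}
D<d\iff d_2<n,\qquad\quad D\le d\iff d_2\le2\lceil n/2\rceil .
\end{equation}

2. For $s>\sm$ the condition $\sup_{t>0}\|\chi F(t\,\cdot)\|_{H^s}<\infty$ implies that $F(L)$ is of weak type $(1,1)$ \cite[Theorem~4.6]{Ma1}. Conversely, such a theorem forces $s\ge d/2$ \cite{MM3} and $s\ge\sw$. For the last inequality interpolate with $L^2$, apply H\"older's inequality to the kernel of $\chi(L)e^{it\sqrt L}$ on the ball of radius $2|t|$, outside which it decays rapidly, and let $p\to1$. So the formula for $\sm$ in Theorem~\ref{main}(c) gives the sharp order in the Mihlin--H\"ormander theorem. Dyadic decomposition and interpolation also show that $(I+t^2L)^{-s/2}\cos(t\sqrt L)$ is bounded on $L^p$, uniformly in $t$, for $s>2\sw|1/p-1/2|$.

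3. M\'etivier groups satisfy $d_2<d_1$, so The\-o\-rem~\ref{upper} contains the equality $\sw=(d-1)/2$ of \cite{MM4}. We do not address endpoint estimates. Nor do we determine the exponents for all exceptional $W$, or for $\ell<\lfloor d_1/2\rfloor-1$.

\section{Finite speed propagation}

Fix a lattice $\Gamma\subset W$ and a function $0\le\psi\in C_c^\infty(W)$ with $\sum_{a\in\Gamma}\psi(\cdot-a)=1$. Fix also $0<\e<1$, and let $\tau$ vary in a compact subset of $(0,\infty)$. Put
\begin{gather*}
v(t)=\cos(t\sqrt L)p_{\tau/2},\qquad v_a(t)=\psi(\tau R\U-a)v(t),\\
\Gamma_R=\{a\in\Gamma:|a|\le R^{1+\e}\},\qquad E_a=\delta_{R^{1+2\e}}P_a .
\end{gather*}

\begin{lemma}\label{fs}
For all $t$ and $a$ we have $\|v(t)\|_1+\|v_a(t)\|_1\le C(R+|t|)^C$. Moreover
$$
\Big\|v(t)-\sum_{a\in\Gamma_R}v_a(t)\Big\|_1+\sum_{a\in\Gamma_R}\|v_a(t)\|_{L^1(G\setminus E_a)}
$$
is negligible, uniformly in $\tau$ and in $|t|\le R^{1+\e}$.
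\end{lemma}

\begin{proof}
We may assume that $t\ge0$. The energy density $e=|\partial_tv_a|^2+|\nabla v_a|^2$ satisfies $\partial_te=2{\rm Re}\sum X_j(\overline{\partial_tv_a}\,X_jv_a)$. Hence for locally Lipschitz weights $\omega(t,g)$ of polynomial growth
\begin{equation}\label{energy}
\frac{\rm d}{{\rm d}t}\int_G\omega e\le\int_G(\partial_t\omega+|\nabla\omega|)\,e .
\end{equation}
The function $v_a(0)$ is the convolution in $u$ of $p_{\tau/2}$ with a function bounded by $C_jR^{-d_2}(1+|u|/R)^{-j}$ for all $j$. Therefore
\begin{equation}\label{init}
\int_G(1+|x|+|u|/R)^{j}\big(|v_a(0)|^2+e(0)\big)\le C_j .
\end{equation}
Conservation of energy and (\ref{energy}) with $\omega=(|g|-t)_+^{2j}$ give
\begin{equation}\label{mom}
\int_G(1+|g|)^{2j}e(t)\le C_j(R+t)^{2j}.
\end{equation}
Integrating $\partial_tv_a$ we get $\|(1+|g|)^jv_a(t)\|_2\le C_j(R+t)^{j+1}$. The same argument applies to $v$. For every set $E$,
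$$
\|f\|_{L^1(E)}\le C\|f\|_{L^2(E)}^{1/2}\|(1+|g|)^{2Q}f\|_2^{1/2}.
$$
This proves the first assertion. As $\Gamma_R$ has $O(R^{2d_2})$ elements, it also shows that it is enough to prove the second one for $L^2$ norms.

The partial Fourier transform of $v-\sum_{\Gamma_R}v_a$ is dominated by $|v^\mu|$ and vanishes for $|\mu|\le R^\e/C$. All derivatives of $v(t)$ in $u$ are bounded in $L^2$. So this difference is negligible in $L^2$.

Now fix $a\in\Gamma_R$, put $\Lambda=\Lambda_a$, and let $t\le R^{1+\e}$. The fields $\widetilde X_j$ commute with $X_i$, $L$ and $\U$. By (\ref{riesz}) the functions $X^I\widetilde X^Jv_a$ and $X^I\widetilde X^J\partial_tv_a$ are therefore bounded in $L^2$ by constants which depend only on $I$ and $J$. The operator $X_j-\widetilde X_j$ multiplies $f^\mu$ by $i(\mu x)_j$. On the support of $\psi(\tau R\mu-a)$ we have $|\Lambda x|\le C|x|+CR|\mu x|$. Since $|x|\le|g|$, Plancherel's theorem in $u$ and (\ref{mom}) yield
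\begin{equation}\label{slab}
\int_G|\Lambda x|^{2j}e(t)\le C_jR^{2j(1+\e)} .
\end{equation}
Put $\lambda=R^{1+3\e/2}$. By (\ref{init}) and (\ref{slab}), $v_a(t)$ is negligible in $L^2$ outside the slab $\{|\Lambda x|\le\lambda\}$.

Next let $N=M\Lambda-\Lambda M^\top\in\Omega_a$, $\|M\|\le1$, and put
$$
\varphi(x,u)=N\cdot u+\tfrac12\langle M\Lambda x,x\rangle .
$$
Then $\nabla\varphi=\frac12Nx+\frac12(M\Lambda+\Lambda M^\top)x=M\Lambda x$, so $|\nabla\varphi|\le\lambda$ in the slab. Take a smooth nondecreasing function $h$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and let $\omega=h(\varphi-\lambda(R+t))$. The right side of (\ref{energy}) is at most $C\int(|\Lambda x|-\lambda)_+e$, which is negligible by (\ref{slab}). We have $|\varphi|\le CR^{1+\e}(|u|+|x|^2)$. So by (\ref{init}) the integral of $|v_a(0)|^2+e(0)$ over $\{\varphi\ge\lambda R\}$ is negligible too. It follows that $\partial_tv_a(t)$, and hence $v_a(t)$, is negligible in $L^2$ on $\{\varphi\ge3\lambda R^{1+\e}\}$. The same is true for $-\varphi$. As $|\langle M\Lambda x,x\rangle|\le\lambda^2$ in the slab, $v_a(t)$ is negligible in $L^2$ on $\{|N\cdot u|\ge4R^{2+3\e}\}$.

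Apply this to $d_2$ elements of $\Omega_a$ with maximal determinant. Every element of $\Omega_a$ is their linear combination with coefficients in $[-1,1]$. Since $4d_2R^{2+3\e}\le R^{2+4\e}$ for large $R$, the lemma follows.
\end{proof}

\section{Wave propagator, proof of Theorem~\ref{all}(a)}

For $\alpha\in C_c^\infty(0,\infty)$ and $1\le\sigma\le2$ put
\begin{equation}\label{F}
F_{R,\sigma}(\lambda)=R^{1/2}\int e^{-iR\sigma/\tau}e^{-\tau(1+iR)\lambda}\alpha(\tau)\dd\tau .
\end{equation}
By the method of stationary phase $F_{R,\sigma}(\lambda)=e^{-2iR\sqrt{\sigma\lambda}}\chi_{R,\sigma}(\lambda)$, up to an error which is negligible in the Schwartz space on $[0,\infty)$. The functions $\chi_{R,\sigma}$ form a bounded subset of $C_c^\infty(0,\infty)$. Up to $O(1/R)$ they equal $\alpha(\sqrt{\sigma/\lambda})$ times a smooth nonvanishing factor. Hence for every $\alpha$ and every $s>\sw$
\begin{equation}\label{sub1}
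\|F_{R,1}(L)\|_{1\to1}\le CR^s .
\end{equation}
Conversely, given $\chi$ we can choose $\alpha$ so that the functions $\chi(\sigma\,\cdot)/\chi_{R,\sigma}$ are bounded in $C_c^\infty(0,\infty)$ for large $R$. By dilation invariance we then have
\begin{equation}\label{sub2}
\|\chi(L)e^{-2iR\sqrt L}\|_{1\to1}\le C+C\int_1^2\|F_{R,\sigma}(L)\|_{1\to1}\dd\sigma .
\end{equation}
The opposite sign of time is obtained by complex conjugation.

The next lemma produces the thin shells. We refer to \cite{DM} for globally subanalytic functions and o-minimal structures. The class of globally subanalytic functions contains all semialgebraic functions and the restrictions of real analytic functions to compact cubes, and it is closed under composition. We need two results. If the fibres of a globally subanalytic family of sets have finite volume, then the volume is a polynomial in globally subanalytic functions of the parameter and their logarithms \cite{CLR}. Such functions are definable in the structure $\R_{\rm an,exp}$, which is o-minimal \cite{DM}.

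\begin{lemma}\label{sparse}
Let $\phi$, $y$ and $J$ be globally subanalytic functions of $\nu\in W$ and of a finite-dimensional parameter, with values in $\R$, $\R^l$ and $\mathbf C$ respectively. Let $\Theta(c,y)$ be a Schwartz function on $\R\times\R^l$ whose Fourier transform in $c$ vanishes on a fixed neighbourhood of $0$. For all $\e>0$ and $j$ there is a constant $C$ with the following property. For each $R\ge1$ and each value of the parameter for which $J$ is integrable,
$$
\Big|\int\Theta(\phi(\nu)-c,y(\nu))J(\nu)\dd\nu\Big|\le CR^{-j}\int|J(\nu)|\dd\nu
$$
for all $c$ outside a set of measure at most $CR^\e$.
\end{lemma}

\begin{proof}
Suppose first that $l=0$. Splitting $J$ into four parts we may assume that $J\ge0$. The function $M(c)=\int_{\phi\le c}J\dd\nu$ is definable in $\R_{\rm an,exp}$, jointly in $c$ and the parameter. Fix an integer $K\ge1$. By o-minimality there is a set $Z\subset\R$, of cardinality bounded independently of the parameter, such that on each component of $\R\setminus Z$ the function $M$ is of class $C^{K+1}$ and both $M^{(K)}$ and $M^{(K+1)}$ have constant sign. We may assume that $Z\ne\emptyset$.

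Thus $|M^{(K)}|\ge|M^{(K)}(c)|$ on an interval of length $\dist(c,Z)$ on one side of $c$. Taking a finite difference of order $K$ on this interval we get
$$
|M^{(K)}(c)|\le C_K\dist(c,Z)^{-K}\sup M .
$$
Let $r=\dist(c,Z)\ge1$. We can write $\Theta=\Theta_1^{(K-1)}$ with a Schwartz function $\Theta_1$. Split it smoothly as $\Theta_2+\Theta_3$, where $\Theta_2$ is supported in $[-r/2,r/2]$, $|\Theta_2|\le|\Theta_1|$ and $|\Theta_3^{(K-1)}|\le C_Kr^{-K}$. Integration by parts in the term with $\Theta_2$ gives
\begin{equation}\label{sp}
\Big|\int\Theta(\phi-c)J\dd\nu\Big|=\Big|\int\Theta(c'-c)\dd M(c')\Big|\le C_Kr^{-K}\int J\dd\nu .
\end{equation}

In general put $\eta=\e/(2l+1)$. The region $|y|\ge R^\eta$ gives a negligible multiple of $\int|J|$. Cover the rest of $\R^l$ by $O(R^{2l\eta})$ disjoint cubes $q$ with side $R^{-\eta}$ and centres $y_q$. On each cube replace $\Theta$ by its Taylor polynomial in $y$ of degree $K-1$. The total error is at most $C_KR^{-K\eta}\int|J|$. Now apply (\ref{sp}) to the functions $\partial_y^\gamma\Theta(\cdot,y_q)$ and $J\,(y-y_q)^\gamma\mathbf 1_q(y)$, treating the cube as an additional parameter. We obtain the bound $C_KR^{-K\eta}\int|J|$ outside the $R^\eta$-neighbourhood of $O(R^{2l\eta})$ points. It remains to take $K\ge j/\eta$.
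\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}(a)]
For $a\in\Gamma_R$ put $k_a(\tau)=\psi(\tau R\U-a)p_{\tau(1+iR)}$ and
$$
w_a(\sigma)=R^{1/2}\int e^{-iR\sigma/\tau}k_a(\tau)\alpha(\tau)\dd\tau .
$$
If $z=\tau(\frac12+iR)$, then ${\rm Re}(1/z)\ge R^{-2}/C$ and
$$
p_{\tau(1+iR)}=(4\pi z)^{-1/2}\int_\R e^{-t^2/4z}v(t)\dd t .
$$
So by Lemma~\ref{fs}
\begin{equation}\label{w1}
\|F_{R,\sigma}(L)\|_{1\to1}\le C+\sum_{a\in\Gamma_R}\|w_a(\sigma)\|_{L^1(E_a)} .
\end{equation}
Plancherel's theorem in the variable $1/\tau$ and (\ref{pl}) give
\begin{equation}\label{w2}
\int_1^2\|w_a(\sigma)\|_2^2\dd\sigma\le C\int\|k_a(\tau)\|_2^2|\alpha(\tau)|^2\dd\tau\le CR^{-d_2}.
\end{equation}

Now fix $g=(x,u)$ and put $\kappa=i+1/R$. The substitution $\nu=\tau R\mu$ in (\ref{mehler}) shows that
$$
k_a(\tau)(g)=c_R\,\tau^{-Q/2}\int\psi(\nu-a)J(\nu)e^{i\phi(\nu)/\tau}\dd\nu ,
$$
where $|c_R|\le1$,
$$
J(\nu)=\prod_j\frac{\kappa b_j(\nu)}{\sinh\kappa b_j(\nu)},\qquad
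\phi(\nu)=\frac1R\Big(\nu\cdot u+\frac i4\langle B_\nu\coth(\kappa B_\nu)x,x\rangle\Big).
$$
These functions do not depend on $\tau$. They satisfy $|J|\le(2R)^{n/2}$ and ${\rm Im}\,\phi\ge0$. We restrict them to a ball $|\nu-a|\le C$ which contains the support of $\psi(\nu-a)$.

The ordered eigenvalues $\beta_p(\nu)$ of $B_\nu$ and its spectral projections are semialgebraic in $\nu$. On our ball $\beta_p(\nu)-\beta_p(a)$ is bounded, and
$$
e^{\kappa\beta_p(\nu)}=\omega_p\,e^{\kappa(\beta_p(\nu)-\beta_p(a))},\qquad \omega_p=e^{\kappa\beta_p(a)} .
$$
We regard $\omega_1,\dots,\omega_n$ as free complex parameters, along with $a$, $g$ and $R$, and define quotients by zero to be zero. Then $J$ and $\phi$ are members of fixed globally subanalytic families. Apply Lemma~\ref{sparse} with the phase ${\rm Re}\,\phi$, with $y=(y_1,y_2)=({\rm Im}\,\phi,\nu-a)$, $c=R\sigma$ and
$$
\Theta(c,y)=h(y_1+1)\psi(y_2)\int e^{(ic-y_1)/\tau}\tau^{-Q/2}\alpha(\tau)\dd\tau ,
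$$
where $h$ is as in the proof of Lemma~\ref{fs}. We find that $|w_a(\sigma)(g)|\le C_jR^{-j}$ for $\sigma$ outside a set of measure $C_jR^{\e-1}$. Hence
$$
\int_1^2|w_a(\sigma)(g)|\dd\sigma\le C_jR^{(\e-1)/2}\Big(\int_1^2|w_a(\sigma)(g)|^2\dd\sigma\Big)^{1/2}+C_jR^{-j}.
$$
Fix a large $j$ and integrate over $E_a$, whose measure is $R^{Q(1+2\e)}|P_a|$. By (\ref{w1}), (\ref{w2}) and the Cauchy--Schwarz inequality, since $Q-d_2=d$,
$$
\int_1^2\|F_{R,\sigma}(L)\|_{1\to1}\dd\sigma\le C+CR^{(d-1)/2+(Q+1)\e}\sum_{a\in\Gamma_R}|P_a|^{1/2}.
$$
By (\ref{slow}) the sum is $O(R^{(1+\e)\beta})$. As $\e$ is arbitrary, (\ref{sub2}) completes the proof.
\end{proof}

\section{Spectral multipliers, proof of Theorem~\ref{all}(b)}

\begin{proof}
Let $s>d/2+\beta$ and let $F$ be supported in $[1/2,2]$, with $\|F\|_{H^s}=1$. Put $H(\lambda)=F(\lambda^2)e^{\lambda^2/2}$. Let $H=\sum H_R$, $R=1,2,4,\dots$, be a Littlewood--Paley decomposition into even functions with $\widehat{H_R}$ supported in $[-R,R]$. The kernel of $F(L)$ is the sum of the functions
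$$
K_R=H_R(\sqrt L)p_{1/2}=\frac1{2\pi}\int_{-R}^R\widehat{H_R}(t)v(t)\dd t ,
$$
where now $\tau=1$. We have $\|H_R\|_2\le CR^{-s}$. Since $H$ vanishes near $[-1/2,1/2]$, we also have $|H_R|\le CR^{-s}$ on this interval. Therefore
$$
\sup_{\lambda\ge0}\int_1^2|H_R(\sigma\lambda)|^2\dd\sigma\le CR^{-2s}.
$$
If $A\subset W$ is a symmetric convex body and $1\le\sigma\le2$, then $A\subseteq\sigma^2A$. By homogeneity
$$
\|\mathbf 1_A(\U)K_R\|_2^2\le\|\mathbf 1_{\sigma^2A}(\U)K_R\|_2^2
=\sigma^Q\|\mathbf 1_A(\U)H_R(\sigma\sqrt L)p_{\sigma^2/2}\|_2^2 .
$$
The last norm can only increase if we replace $p_{\sigma^2/2}$ by $p_{1/2}$. Averaging over $\sigma$ and using the spectral theorem and (\ref{pl}) we get
\begin{equation}\label{m1}
\|\mathbf 1_A(\U)K_R\|_2\le CR^{-s}|A|^{1/2}.
\end{equation}

Choose a maximal family of points $\nu_i$, $|\nu_i|\le R^{1+\e}$, for which the sets $\nu_i+\frac12A_{\nu_i}$ are disjoint. For each $a\in\Gamma_R$ the set $a+\frac12A_a$ meets one of them. This gives a partition of $\Gamma_R$ into classes $\Gamma^i$ such that $|\Lambda_ax|$ is comparable with $|\Lambda_{\nu_i}x|$ for $a\in\Gamma^i$. Note that $A_a$ contains $a$ and a fixed ball about $0$. So by (\ref{slow}), for $a\in\Gamma^i$, the function $\psi(\cdot-a)$ is supported in $CA_{\nu_i}$, and $P_a\subseteq\delta_CP_{\nu_i}$.

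We estimate $\sum_{a\in\Gamma^i}\psi(R\U-a)K_R$ on $\delta_{CR^{1+2\e}}P_{\nu_i}$ by the Cauchy--Schwarz inequality and (\ref{m1}) with $A=CR^{-1}A_{\nu_i}$. What remains of $K_R$ is negligible by Lemma~\ref{fs}. Thus, up to a negligible term,
\begin{align*}
\|K_R\|_1&\le CR^{d/2+Q\e-s}\sum_i|A_{\nu_i}|^{1/2}|P_{\nu_i}|^{1/2}\\
&\le CR^{d/2+Q\e-s}\int_{|\nu|\le CR^{1+\e}}|P_\nu|^{1/2}|A_\nu|^{-1/2}\dd\nu .
\end{align*}
In the last step we used (\ref{slow}) and the disjointness of the sets $\nu_i+\frac12A_{\nu_i}$. For small $\e$ these bounds are summable over $R$.
\end{proof}

\section{Volume estimates, proof of Theorem~\ref{upper}}

\begin{proof}
The integrands in Theorem~\ref{all} are bounded for $|\nu|\le1$, so let $1\le|\nu|\le R$. Let $\lambda_1\le\dots\le\lambda_n=\lambda$ be the eigenvalues of $\Lambda_\nu$, and put $t_q=\lambda/\lambda_q\in[1,\lambda]$. We write matrices in an orthonormal eigenbasis of $\Lambda_\nu$. Then
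\begin{align*}
\Omega_\nu&\supseteq W\cap\{|N_{pq}|\le\lambda_q/n\text{ for }p<q\},\\
A_\nu&\supseteq W\cap\{|N_{pq}|\le\lambda_p/n\text{ for }p<q\}.
\end{align*}

The ball of radius $\lambda$ in $W$ is covered by $C\prod_qt_q^{q-1}$ translates of half of the first box. One of them contains at least the average share of its measure, and the differences of points of this share belong to $\Omega_\nu$. So $|\Omega_\nu|\ge C^{-1}\lambda^{d_2}\prod t_q^{1-q}$. The volume of the polar of $\Omega_\nu$ is at most $C/|\Omega_\nu|$, and $\det\Lambda_\nu=\lambda^n/\prod t_q$. Hence
\begin{equation}\label{vP}
|P_\nu|\le C\lambda^{-d}\prod_qt_q^{\,q}.
\end{equation}

The set $A_\nu$ contains the cone with vertex $\nu$ and base $A_\nu\cap\nu^\perp$. A $j$-dimensional central section of a box has volume at least a constant times the product of the $j$ shortest sides. (Replace the box by an ellipsoid and use the minimax principle.) So if $I$ is the set of the first $d_2-1$ pairs $p<q$ in the lexicographic order, then
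\begin{equation}\label{vA}
|A_\nu|^{-1}\le C\lambda^{-d_2}\prod_{(p,q)\in I}t_p .
\end{equation}

Divide the set $1\le|\nu|\le R$ into $O((\log R)^n)$ classes according to the dyadic sizes of $\lambda_1,\dots,\lambda_n$. We claim that the measure of a class is at most
\begin{equation}\label{mass}
C\lambda^{d_2}\prod_qt_q^{1-q}.
\end{equation}
Indeed, $\mu=\nu/\lambda$ stays in a compact subset of $W\setminus\{0\}$. We cover it by finitely many small neighbourhoods in which the map (\ref{block}) is a submersion. In such a neighbourhood $t_q\le C$ for $q>k$, and the $q$-th smallest singular value of $m(\mu)$ is at most $C/t_q$. By Weyl's integration formula the density of the numbers $b_1\le b_2\le\dots$ on $\so(k)$ is a multiple of $\prod_{i<j}(b_j^2-b_i^2)^2$, with the additional factor $\prod b_j^2$ for odd $k$. It is at most $C\prod b_j^{4j-4}$ for even $k$ and $C\prod b_j^{4j-2}$ for odd $k$. The singular values equal to $b_j$ have the indices $q=2j-1,2j$ in the first case and $q=2j,2j+1$ in the second. So $m(\mu)$ lies in a set of measure at most $C\prod_{q\le k}t_q^{1-q}$, and (\ref{mass}) follows.

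By (\ref{vP}) and (\ref{mass}), each class contributes to the integral in Theorem~\ref{all}(a) at most
$$
C\lambda^{(d_2-n)/2}\prod_qt_q^{1-q/2}\le C\lambda^{(d_2-n)/2}t_1^{1/2}\le C\lambda^{(d_2-n+1)/2}.
$$
Thus $\sw\le(d-1)/2$ if $d_2<n$.

For the other integral put $s_k=t_k/t_{k+1}\ge1$, $1\le k<n$. Then $t_q=\prod_{k\ge q}s_k$ and $\prod s_k\le\lambda$. The nonzero singular values of $\nu$ come in pairs, so $s_k=1$ unless $k\in\mathcal K$. The number of pairs in $I$ with $p\le k$ is $\binom k2+\rho_k$, and $\sum_{q\le k}(2-q)=k-\binom k2$. By (\ref{vP}), (\ref{vA}) and (\ref{mass}), the square of the contribution of a class is at most
$$
C\lambda^{-n}\prod_qt_q^{2-q}\prod_{(p,q)\in I}t_p
=C\lambda^{-n}\prod_{0<k\in\mathcal K}s_k^{D_k-d_2}\le C\lambda^{\max\{d,D\}-d}.
$$
Theorem~\ref{all}(b) gives $\sm\le\frac12\max\{d,D\}$. If $d_2\ge n$, then $D\ge d$ and $\sw\le\sm\le D/2$. The last sentence of the theorem follows from (\ref{arith}) and (\ref{known}).
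\end{proof}

\section{Lower bounds for the wave propagator}

Let $\mu_0\in W$ have corank $k\ge1$ and rank $2r>0$, and suppose that its nonzero eigenvalues $\pm ib_j$, $0<b_1<\dots<b_r$, are simple. Then the function
$$
\Sigma(\mu)=\sum_{j=1}^r(2j-1)b_j(\mu)
$$
is smooth and homogeneous of degree one near $\mu_0$. Put $V=\ker\mu_0$ and
$$
T=\{N\in W:\ NV\subseteq V^\perp\},\qquad W_0=\{N\in W:\ NV=0\}.
$$
Let $\mathcal T\subseteq\Hom(V,V^\perp)$ be the space of all restrictions $N|_V$, $N\in T$. For $y\in V$ and $U\in\so(V)$ define a symmetric bilinear form on $\Hom(V,V^\perp)$ by
$$
q_{y,U}(Y,Y')=\tr(Y'^\top\mu_0^{-1}YU)+i\langle Yy,Y'y\rangle ,
$$
where $\mu_0$ is inverted on $V^\perp$. Put $\gamma_k=\max\{0,r-1-\ell\}$. We call the pair $(W,\mu_0)$ \emph{regular} if in addition
\begin{enumerate}
\item the compression maps $W$ onto $\so(V)$, and $\dim\mathcal T=\rho_k$;
\item the determinant of $q_{y,U}$ on $\mathcal T$ is not identically zero in $(y,U)$;
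\item the Hessian of $\Sigma|_{W_0}$ at $\mu_0$ has nullity at most $1+\gamma_k$.
\end{enumerate}
If the compression is onto, then $\dim T=d_2-\binom k2$. Since $\mu_0\in W_0$, the number $\rho_k$ is then the largest possible dimension of $\mathcal T$.

\begin{lemma}\label{lower}
If $(W,\mu_0)$ is regular, then $\sw\ge(D_k-\gamma_k)/2$.
\end{lemma}

\begin{proof}
We test the kernel $K$ of $F_{R,1}(L)$ against a localized piece of itself. Write $\rho=\rho_k$, $\kappa=\binom k2$ and $f=\dim W_0=d_2-\kappa-\rho$. We identify $V$ with $\R^k$ by means of $O'(\mu_0)$.

{\em Coordinates.} Complete $O'(\mu)$ to a smooth orthogonal matrix $(O'(\mu),O''(\mu))$ which brings $\mu$ to block diagonal form, with one block $m(\mu)$ and $r$ blocks of size two with eigenvalues $\pm ib_j(\mu)$. Put $x'=O'(\mu)^\top x$ and $x''=O''(\mu)^\top x\in(\R^2)^r$.

Near $\mu_0$ the set $Z=\{m=0\}=W\cap Z_k$ is a manifold with tangent space $T$ at $\mu_0$. On $Z$ the map $\zeta\mapsto\ker\zeta$ has the differential $N\mapsto-\zeta^{-1}N|_{\ker\zeta}$. By (a) its rank at $\mu_0$ is the largest possible, so it equals $\rho$ near $\mu_0$. The fibres of this map are open subsets of linear spaces. Hence $Z$ has coordinates $(\theta,\eta)\in\R^\rho\times\R^f$ in which $\zeta(\theta,\eta)$ is linear in $\eta$ and $\ker\zeta=V_\theta$ depends only on $\theta$. We let $\theta=0$ at $\mu_0$. The matrix $O'(\zeta)$, the map ${\rm d}m_\zeta$ and the tangent space $T_\theta=\ker{\rm d}m_\zeta$ also depend only on $\theta$. On $W$ we use local coordinates $\mu=\mu(m,\zeta)$ with $\mu(0,\zeta)=\zeta$, and we put $\nu=Rm\in\so(k)$.

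{\em The base point.} For $y'\in\R^k$ and $\nu\in\so(k)$, $\|\nu\|<\pi$, let
$$
S(y',\nu)=\tfrac14\langle B_\nu\cot(B_\nu)y',y'\rangle .
$$
By \cite[Proposition~6]{MM3} there is a point $(y_0,\nu_0)$ with $\|\nu_0\|<1$ at which $\det\nabla_\nu^2S\ne0$. (For $k=1$ the condition is empty.) The map $(y',\nu)\mapsto(y',-\nabla_\nu S)$ is open near this point. Put $U_0=-\nabla_\nu S(y_0,\nu_0)$. By (b) we can move the point slightly so that $q_{y_0,U_0}$ is nondegenerate on $\mathcal T$. Then for $Y\in\mathcal T$
\begin{equation}\label{inj}
Yy_0=0\ \text{ and }\ \tr(Y'^\top\mu_0^{-1}YU_0)=0\ \ \forall\,Y'\in\mathcal T\quad\Longrightarrow\quad Y=0 .
\end{equation}
Multiplying $y_0$ and $\mu_0$ by positive numbers preserves (\ref{inj}), (a), (c) and the nondegeneracy of $\nabla^2_\nu S$. Put
$$
\Psi(\tau,y',\nu,\zeta)=\frac{S(y',\tau\nu)-1}\tau-\tau\Sigma(\zeta).
$$
At $(1,y_0,\nu_0,\mu_0)$ we have $\partial_\tau\Psi=1-\Sigma(\mu_0)+O(|y_0|^2)$ and $\partial_\tau^2\Psi=-2+O(|y_0|^2)$. We make $y_0$ small and then rescale $\mu_0$ so that $\partial_\tau\Psi=0$ and $\partial_\tau^2\Psi\neq0$ at this point.

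{\em The test function.} Let $\mathcal L_j$ be the Laguerre polynomials and put
$$
h_\mu(x'')=\prod_{j=1}^r\mathcal L_{j-1}\big(b_j|x_j''|^2/2\big)\,e^{-b_j|x_j''|^2/4}.
$$
This is an eigenfunction of $\sum_j(-\partial_{x_j''}\cdot\partial_{x_j''}+b_j^2|x_j''|^2/4)$ with eigenvalue $\Sigma(\mu)$, and $h_\mu(0)=1$. The kernel (\ref{mehler}) is the product of the heat kernel of this oscillator, with one variable at the origin, and of the function $p_z^m(x')$ given by (\ref{mehler}) in dimension $k$. So $\int p_z^\mu h_\mu\dd x''=e^{-z\Sigma(\mu)}p_z^m(x')$. We take $z=\tau(1+iR)$, $m=\nu/R$ and $x'=Ry'$. If $\alpha$ is supported near $1$ and $(y',\nu,\zeta)$ is near $(y_0,\nu_0,\mu_0)$, then (\ref{F}) gives
$$
\widetilde K(\mu,x'):=\int K^\mu h_\mu\dd x''
=R^{(1-k)/2}\int e^{iR\Psi}a(\tau,y',\nu,\zeta,1/R)\alpha(\tau)\dd\tau .
$$
Here $a$ is smooth and nonvanishing up to $1/R=0$. We choose $\alpha$ with $\alpha(1)=1$, and a smooth function $\omega\ge0$ supported near $(y_0,\nu_0,\mu_0)$ and positive there. Both supports will be small but independent of $R$. Define a Schwartz function $\Phi$ on $G$ by
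$$
\Phi^\mu(x)=\omega(y',\nu,\zeta)\widetilde K(\mu,x')h_\mu(x'').
$$
By stationary phase in $\tau$ we have $|\widetilde K|\ge R^{-k/2}/C$ near $(y_0,\nu_0,\mu_0)$. Therefore
\begin{equation}\label{pair}
\int_GK\overline\Phi=(2\pi)^{-d_2}\iint\omega|\widetilde K|^2\dd x'\dd\mu\ge R^{-\kappa}/C .
\end{equation}
We shall prove that for every $\e>0$
\begin{equation}\label{sup}
\|\Phi\|_\infty\le CR^{-\kappa-(D_k-\gamma_k)/2+\rho\e}.
\end{equation}
Together with (\ref{pair}) and (\ref{sub1}) this implies the lemma.

{\em First localization.} Consider $\Phi(Ry,R^2w)$ for $y\in\R^n$ and $w\in W$. Because of the support of $\omega$ and the decay of $h_\mu$, it is negligible unless $y$ is close to $y_0$. For such $y$ and fixed $\tau$ write the inverse Fourier transform in the variable $\xi=R\mu$. The phase is $R(\xi\cdot w+\Psi)$, and all $\xi$-derivatives of $\Psi$ and of the amplitude are bounded. Moreover $\nabla_\xi\Psi={\rm d}m_\mu^\top\nabla_\nu\Psi+O(1/R)$. Integration by parts shows that $\Phi$ is negligible unless $w$ is close to $w_0={\rm d}m_{\mu_0}^\top U_0$. Here ``close'' refers to neighbourhoods which shrink with the supports of $\alpha$ and $\omega$.

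For $(y,w)$ close to $(y_0,w_0)$ we expand $\mu(\nu/R,\zeta)$, $O'(\mu)$ and $O''(\mu)$ in powers of $1/R$. We get
\begin{equation}\label{osc}
\Phi(Ry,R^2w)=R^{(1-k)/2-\kappa}\iiint e^{iR^2\zeta\cdot w+iR\Psi_1}a_1\dd\tau\dd\nu\dd\zeta ,
\end{equation}
where
$$
\Psi_1=\big(\partial_m\mu(0,\zeta)\nu\big)\cdot w+\Psi(\tau,O'(\zeta)^\top y,\nu,\zeta).
$$
The amplitude $a_1$ is a smooth function of $(\tau,\nu,\zeta,y,w,1/R)$ and of $RO''(\zeta)^\top y$. It has small support in $(\tau,\nu,\zeta)$ and is a Schwartz function of the last argument.

{\em Localization in $\theta$.} Put $\Xi(\theta)=(y-\Pi_{V_\theta}y,\ \Pi_{T_\theta}w)$. With a negligible error we can insert in (\ref{osc}) smooth cutoffs in $\theta$ which restrict both components of $\Xi$ to size $O(R^{\e-1})$. For the first component this follows from the decay of $a_1$. For the second we integrate by parts in the variables $(R\theta,R\eta)$. Where $|\Pi_{T_\theta}w|\ge R^{\e-1}$, the gradient of the phase in these variables has length at least $R^\e/C$. The higher derivatives of the phase, and all derivatives of $a_1$ and of the cutoffs, are bounded.

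We claim that $\partial_\theta\Xi$ is injective at $\theta=0$, $y=y_0$, $w=w_0$. A tangent vector corresponds to some $Y\in\mathcal T$, and it moves $V$ with velocity $X=-\mu_0^{-1}Y$. The derivative of the first component of $\Xi$ is $-Xy_0$. Let $N_\theta\in T_\theta$ be a smooth family and put $U_\theta=O'U_0O'^\top\in\so(V_\theta)\subseteq\so(n)$. Then $N_\theta\cdot U_\theta=0$ and $N_\theta\cdot w_0=N_\theta\cdot U_0$. So the derivative of $N_\theta\cdot w_0$ is
$$
-N_0\cdot(XU_0+U_0X^\top)=-\tr\big((N_0|_V)^\top XU_0\big),
$$
and the claim follows from (\ref{inj}). If our neighbourhoods are small, the remaining values of $\theta$ therefore form a set of measure $O(R^{(\e-1)\rho})$.

{\em Stationary phase.} Fix $\theta$ and integrate in $(\tau,\nu,\eta)$. The term $R^2\zeta\cdot w$ is linear in these variables. The derivatives of $a_1$ in these variables are bounded, because $O''(\zeta)^\top y=O''(\zeta)^\top(y-\Pi_{V_\theta}y)$ has $\eta$-derivatives of size $O(|O''(\zeta)^\top y|)$. For $\theta=0$ we have ${\rm d}m_\zeta={\rm d}m_{\mu_0}$. So for $\theta=0$, $y=y_0$ and $w=w_0$
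$$
\Psi_1=\nu\cdot U_0+\frac{S(y_0,\tau\nu)-1}\tau-\tau\Sigma(\zeta),\qquad\zeta\in W_0 .
$$
Consider the Hessian of this function at $(1,\nu_0,\mu_0)$. Since $\Sigma$ is homogeneous, the row of the direction $\mu_0\in W_0$ has a single nonzero entry, namely $-\Sigma(\mu_0)$ in the column of $\tau$. Deleting these two rows and columns lowers the rank by two, and leaves the direct sum of $\nabla_\nu^2S$ and of the Hessian of $-\Sigma$ on $W_0/\R\mu_0$. By (c) the rank is at least $j=1+\kappa+f-\gamma_k$.

Choose $j$ linear variables in which the Hessian is nondegenerate. It stays nondegenerate throughout our neighbourhoods if they are small. Stationary phase in these variables bounds the integral by $CR^{-j/2}$, whatever the linear term is. Altogether
$$
\|\Phi\|_\infty\le CR^{(1-k)/2-\kappa}R^{(\e-1)\rho}R^{-(1+\kappa+f-\gamma_k)/2}.
$$
Since $k+2\rho+\kappa+f=D_k$, this is (\ref{sup}).
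\end{proof}

\section{Generic groups, proof of Theorem~\ref{main}}

\begin{lemma}\label{gen}
For generic $W$, every corank $k\in\mathcal K\setminus\{0\}$ which occurs in $W$ occurs at a point $\mu_0$ such that $(W,\mu_0)$ is regular.
\end{lemma}

\begin{proof}
We may impose Assumption~\ref{tr}. Then only the $k$ with $\binom k2<d_2$ can occur. Fix such a $k$ and a matrix $\mu_0\in Z_k$ with simple nonzero eigenvalues. Conditions (a)--(c) define a Zariski open subset of the Grassmannian of all $W$ which contain $\mu_0$. We show that it is not empty.

Choose $y$ and $U$ so that $y$ and the range of $U$ span $V$. Suppose that a complex $Y$ is annihilated by $q_{y,U}$ on $\Hom(V,V^\perp)$. The imaginary part of $q_{y,U}(Y,\overline Y)$ shows that $Yy=0$. Then $YU=0$, and so $Y=0$. Thus $q_{y,U}$ is a nondegenerate symmetric form, and it is nondegenerate on some complex subspace of dimension $\rho_k$. By Zariski density it is nondegenerate on some real subspace $\mathcal T$ of this dimension.

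Next consider $\Sigma$ on $\so(V^\perp)$. It is invariant under conjugation, and near $\mu_0$ it is linear on the centralizer $\mathfrak t$ of $\mu_0$. Its gradient $N_1\in\mathfrak t$ has the simple eigenvalues $\pm i(2j-1)$. The Hessian vanishes on $\mathfrak t$ and maps each commutator $X\mu_0-\mu_0X$ to $XN_1-N_1X$. So its kernel is $\mathfrak t$, of dimension $r$. Let $f=d_2-\binom k2-\rho_k$. If $f=1$, put $W_0=\R\mu_0$. If $f>1$, then $f=\binom{2r}2-\ell$. In this case diagonalize the Hessian in a basis which contains $\mu_0$, and delete $\ell$ basis vectors other than $\mu_0$, taking those in $\mathfrak t$ first. Let $W_0$ be the span of the rest. The block sum $W=\so(V)\oplus\mathcal T\oplus W_0$ satisfies (a)--(c).

The pairs $(W,\mu_0)$ with $\mu_0\in W\cap Z_k$ form a bundle over $Z_k$. Its dimension is $d_2\ell+d_2-\binom k2$, where $d_2\ell$ is the dimension of the Grassmannian of all $W$. Almost every point of $Z_k$ has simple nonzero eigenvalues. So by the above the pairs which are not regular form a semialgebraic set of smaller dimension. For generic $W$ the fibre of this set over $W$ has dimension less than $d_2-\binom k2$. But $W\cap Z_k$, if not empty, is a manifold of dimension $d_2-\binom k2$.
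\end{proof}

\begin{lemma}\label{occ}
If Assumption~\ref{tr} holds and $d_2\ge n$, then $D=D_k$ for some $k\in\mathcal K\setminus\{0\}$ which occurs as a corank in $W$.
\end{lemma}

\begin{proof}
Note that $D\ge d>D_0$. For a $k$-dimensional subspace $V$ the equation $\mu V=0$ imposes $e_k=\binom k2+k(n-k)$ linear conditions on $\mu$. Let $k$ be the largest element of $\mathcal K$ with $e_k<d_2$. It exists because $e_0,e_1<n$. Then some nonzero $\mu\in W$ has corank at least $k$, and so all coranks $j\in\mathcal K$, $j\le k$, occur.

If $e_j\ge d_2-1$, then $D_j=2d_2-1+j-\binom j2$, which does not increase for $j\ge1$. This proves the lemma if $e_k=d_2-1$. If $e_k\le d_2-2$, it shows that it is enough to find a nonzero element of $W$ of corank greater than $k$. For $k=0$ there is one, because for $x\neq0$ the map $\mu\mapsto\mu x\in x^\perp$ has a kernel in $W$.

Let $k\ge1$ and suppose that there is no such element. Then the set $Z$ of all $\mu\in W\cap Z_k$ with $|\mu|=1$ is compact. Each $\mu\in Z$ is a symplectic form on $(\ker\mu)^\perp$ and so orients this space. We obtain a continuous map from $Z$ to the Grassmannian of oriented $(n-k)$-planes. For every $k$-dimensional $V$ the set of $\mu\in Z$ with $\ker\mu=V$ is the unit sphere of a space of dimension at least two. It is nonempty and connected. So the image of $Z$ contains exactly one orientation of each plane. The oriented Grassmannian is then the disjoint union of two nonempty compact sets, although it is connected.
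\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W$ satisfy Assumption~\ref{tr} and the conclusion of Lemma~\ref{gen}. All upper bounds are given by Theorem~\ref{upper}. If $d_2\ge n$, then Lemmas~\ref{lower}, \ref{gen} and~\ref{occ} give
$$
2\sm\ge2\sw\ge D-\max\{0,\lfloor n/2\rfloor-1-\ell\}.
$$
For $\ell\ge\lfloor n/2\rfloor-1$ this bound, (\ref{known}) and (\ref{arith}) prove (c), and then (a) and (b).

Suppose that $\ell\le\lfloor n/2\rfloor-2$, so that $n\ge4$. Since $\ell<n-1$, the space $W$ contains a nonzero matrix whose entries vanish outside the first row and column. Its corank is $n-2$. We have $\gamma_{n-2}=0$ and $D_{n-2}=d+2n-6-\ell>d$. So $\sm\ge\sw>d/2$ by Lemmas~\ref{lower} and~\ref{gen}, while $d_2>2\lceil n/2\rceil$ by (\ref{arith}). This proves (a) and (b), and the displayed bound gives (c).
\end{proof}

\section{Applications}

The first two statements below concern small dimensions. The third compares the true exponents with the one given by finite speed propagation and the volume of balls.

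\begin{coro}
\begin{enumerate}
\item On the free group $N_{3,2}$, where $d=6$, we have $\sw=\sm=3$. So $\sm=d/2$ does not imply $\sw=(d-1)/2$.
\item For generic $W$ with $(d_1,d_2)=(4,5)$, where $d=9$, we have $\sw=\sm=5$.
\item If $d_2/d_1\to\infty$ and $d_2/d_1^2\to0$, then for generic $W$ both $\sw/Q$ and $\sm/Q$ tend to $1/2$.
\end{enumerate}
\end{coro}

\begin{proof}
In (a) the Grassmannian consists of the single point $W=\so(3)$, and $\ell=0$, $D=6$. In (b) we have $\ell=1$ and $D=D_2=10$. The formula of Theorem~\ref{main}(c) applies in both cases, and in (c) for large $d_1$.

For (c) take $k$ as in the proof of Lemma~\ref{occ}. Then $d_2-2n\le e_k<d_2$ and $kn/2\le e_k$. So $\binom k2\le2d_2^2/n^2=o(d_2)$ and
$$
D\ge d_2+e_k-\binom k2=(2-o(1))d_2 .
$$
On the other hand $D\le2d_2$ and $Q=(2+o(1))d_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich, A stationary set method for estimating oscillatory integrals, arXiv:2103.08844.

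\bibitem{CJLL} R. Chen, R. Jiang, B. Li and H.-Q. Li, The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds, arXiv:2609.23503.

\bibitem{Ch} M. Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, \emph{Trans. Amer. Math. Soc.} 328 (1991), 73--81.

\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, \emph{Illinois J. Math.} 44 (2000), 884--888.

\bibitem{CS} M. Cowling and A. Sikora, A spectral multiplier theorem for a sublaplacian on $SU(2)$, \emph{Math. Z.} 238 (2001), 1--36.

\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem{Fo} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, \emph{Ark. Mat.} 13 (1975), 161--207.

\bibitem{HY} Z. Han and Z. Yang, A sharp spectral multiplier theorem on the Engel group, arXiv:2610.08976.

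\bibitem{He} W. Hebisch, Multiplier theorem on generalized Heisenberg groups, \emph{Colloq. Math.} 65 (1993), 231--239.

\bibitem{Hu} A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, \emph{Studia Math.} 78 (1984), 253--266.

\bibitem{Ma1} A. Martini, Analysis of joint spectral multipliers on Lie groups of polynomial growth, \emph{Ann. Inst. Fourier} 62 (2012), 1215--1263.

\bibitem{Ma2} A. Martini, Spectral multipliers on Heisenberg--Reiter and related groups, \emph{Ann. Mat. Pura Appl.} 194 (2015), 1135--1155.

\bibitem{MM1} A. Martini and D. M\"uller, $L^p$ spectral multipliers on the free group $N_{3,2}$, \emph{Studia Math.} 217 (2013), 41--55.

\bibitem{MM2} A. Martini and D. M\"uller, Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups, \emph{Proc. London Math. Soc.} 109 (2014), 1229--1263.

\bibitem{MM3} A. Martini and D. M\"uller, Spectral multipliers on 2-step groups: topological versus homogeneous dimension, \emph{Geom. Funct. Anal.} 26 (2016), 680--702. Numbering as in arXiv:1508.01687.

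\bibitem{MM4} A. Martini and D. M\"uller, An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of M\'etivier groups, arXiv:2406.04315.

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, \emph{J. Eur. Math. Soc.} 25 (2023), 785--843.

\bibitem{MaMe} G. Mauceri and S. Meda, Vector-valued multipliers on stratified groups, \emph{Rev. Mat. Iberoamericana} 6 (1990), 141--154.

\bibitem{Mi} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980), 331--354.

\bibitem{MSe} D. M\"uller and A. Seeger, Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type, \emph{Anal. PDE} 8 (2015), 1051--1100.

\bibitem{MS1} D. M\"uller and E. M. Stein, On spectral multipliers for Heisenberg and related groups, \emph{J. Math. Pures Appl.} 73 (1994), 413--440.

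\bibitem{MS2} D. M\"uller and E. M. Stein, $L^p$-estimates for the wave equation on the Heisenberg group, \emph{Rev. Mat. Iberoamericana} 15 (1999), 297--334.

\bibitem{Ni} L. Niedorf, Spectral multipliers on two-step stratified Lie groups with degenerate group structure, arXiv:2501.16262.

\bibitem{Ou} E. M. Ouhabaz, Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schr\"odinger operators, arXiv:2610.19469.

\bibitem{Pe} J. C. Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980), 114--145.

\bibitem{Si} A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004), 643--662.

\bibitem{SW} A. Sikora and J. Wright, Imaginary powers of Laplace operators, \emph{Proc. Amer. Math. Soc.} 129 (2001), 1745--1754.

\end{thebibliography}

\end{document}
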